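# The regular polygon minimizes every convex gradient capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solynin and Zalgaller proved that the regular $n$-gon has the least logarithmic capacity among $n$-gons of given area. We prove that it minimizes the capacity associated with $\int G(|\nabla u|)$ for every convex $G\ge 0$ with $G(0)=0$. It does so among all polygons with at most $n$ convex vertices and any number of reflex vertices. For $n$-gons we also prove a quadratic stability estimate whose constant is independent of $G$. The consequences include sharp polygonal inequalities for $p$-capacity and for the exterior Bernoulli energy, and two strengthenings of the Solynin–Zalgaller inequality itself.

## 1. Known and new results

A *polygon* is the closed region bounded by a simple closed polygonal line. A vertex is *convex* if its interior angle is less than $\pi$, and *reflex* if it is greater. We write $|P|$ for area and $R_n(A)$ for a regular $n$-gon of area $A$, with $n\ge3$.

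### Previous work

Solynin and Zalgaller [SZ] proved that the logarithmic capacity of every $n$-gon satisfies
$$
\operatorname{cap}(P)^2\ge \chi_n|P|,\qquad \chi_n=\frac{n\tan(\pi/n)\,\Gamma(1+1/n)^2}{\pi\,2^{4/n}\,\Gamma(1/2+1/n)^2},
$$
with equality only for the regular one. The constants $\chi_n$ strictly decrease. The cases $n=3,4$ are due to Pólya and Szegő [PS], whose Steiner symmetrization argument applies to general gradient energies but fails for $n\ge5$. Laugesen [La] treated logarithmic and Riesz capacities of linear images of symmetric sets.

The interior problems were settled recently. Wang [W] proved the polygonal inequalities for torsion and the first Dirichlet eigenvalue, with quadratic stability. Other proofs are due to Bogosel, Bucur and Fragalà [BBF] for torsion and to Li [Li] for the eigenvalue. These proofs concern the quadratic Dirichlet energy. Wang also studies polygons with at most $n$ convex vertices, and leaves the sharp interior inequality in that class open for $n\ge5$.

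### New results

Let $\mathcal G$ be the class of convex functions $G:[0,\infty)\to[0,\infty)$ with $G(0)=0$. For compact $K\subset\mathbb R^2$ put
$$
C_G(K)=\inf\Big\{\int_{\mathbb R^2}G(|\nabla u|):\ u\text{ Lipschitz with compact support},\ u\ge1\text{ on }K\Big\}.
$$
By truncation we may assume $0\le u\le1$.

**Theorem 1.** *If a polygon $P$ has at most $n$ convex vertices, then*
$$C_G(P)\ge C_G\big(R_n(|P|)\big)\qquad\text{for every }G\in\mathcal G.$$

Let $\alpha(P)=\min\{1,\ |P|^{-1/2}\inf_R d_H(P,R)\}$, where $d_H$ is Hausdorff distance and $R$ ranges over the regular $n$-gons of area $|P|$.

**Theorem 2.** *There is $c_n>0$, depending only on $n$, such that every polygon with at most $n$ sides satisfies*
$$C_G(P)\ge C_G\Big(R_n\big((1+c_n\alpha(P)^2)|P|\big)\Big)\qquad\text{for every }G\in\mathcal G.$$
*The exponent $2$ cannot be lowered.*

**Corollary 3 (logarithmic capacity).** *If $P$ has at most $n$ convex vertices, then $\operatorname{cap}(P)^2\ge\chi_n|P|$, with equality only for the regular $n$-gon. If $P$ has at most $n$ sides, then $\operatorname{cap}(P)^2\ge(1+c_n\alpha(P)^2)\chi_n|P|$.*

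For a polygon with $n$ convex and $r\ge1$ reflex vertices, [SZ] gives only the smaller constant $\chi_{n+r}$.

**Corollary 4.** *Among polygons of given area with at most $n$ convex vertices, the regular $n$-gon minimizes:*

1. *the $p$-capacity $C_{s^p}$ for $1\le p<2$, and it is the only minimizer with at most $n$ sides;*
2. *the exterior Bernoulli energy $\inf_u\{\int|\nabla u|^p+\lambda|\{u>0\}|\}$, taken over the same functions $u$, for all $1<p<\infty$ and $\lambda>0$.*

**Corollary 5 (a polygonal Pólya–Szegő principle).** *Let $P$ have at most $n$ convex vertices, and let $u$ be admissible for $P$. There is a Lipschitz function $u^*$, equal to $1$ on $R_n(|P|)$ and tending to $0$ at infinity, such that $\int G(|\nabla u^*|)\le\int G(|\nabla u|)$ for all $G\in\mathcal G$ simultaneously.*

To my knowledge, for $n\ge5$ the only previously known cases of Theorem 1 are linear $G$, which gives the classical perimeter inequality, and the limiting case [SZ]. In particular, the inequality for $1<p<2$ is new even for convex pentagons.

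### Method and notation

The idea of cutting the exterior into truncated wedges comes from [SZ], but no result of [SZ] is used in the proofs of Theorems 1 and 2. We make a *length*, rather than an area, proportional to the opening angle (§2). A rearrangement based on isotonic regression reduces each piece to a right triangle (§3). Conformal mapping is replaced by a discrete form of the classical Chaplygin–Legendre hodograph transform, which turns the nonlinear problem into a quadratic obstacle problem (§4). The solutions of these obstacle problems can then be averaged (§5).

Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$. For $0<\beta<\pi/2$ let
$$V_\beta=\{(x,y):y\ge0,\ x\ge y\cot\beta\},\qquad \Delta(\beta,l)=V_\beta\cap\{x\le l\cot\beta\}.$$
Thus $\Delta(\beta,l)$ is a right triangle with vertical side $l$. A *horn* in $V_\beta$ is a set
$$T=\{0\le y\le Y,\ y\cot\beta\le x\le f(y)\},$$
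where $f$ is continuous and nondecreasing, $f(y)>y\cot\beta$ on $[0,Y)$, and $f(Y)=Y\cot\beta$. Its *base* is the graph of $f$. Its *length* $l(T)$ is defined by $|T|=|\Delta(\beta,l(T))|$, that is,
$$l(T)^2=2|T|\tan\beta=Y^2-2\tan\beta\int_0^Y(f(Y)-f(y))\,dy.\tag{1}$$
For $K$ in a wedge $V$, define $C_G(K;V)$ by integrating over $V$ only. Put
$$E_G(\beta,l)=C_G(\Delta(\beta,l);V_\beta).$$

## 2. Cutting the exterior

Let $P$ have $m\le n$ convex vertices. Replace each side by a circular arc with the same endpoints and total curvature $\varepsilon$, bent into $P$. For small $\varepsilon$ this gives a Jordan region $Q\subset P$, and $|Q|\to|P|$ as $\varepsilon\to0$.

The convex vertices divide $\partial Q$ into $m$ *chains*. The closed exterior $\Omega$ of $Q$ is strictly convex near every interior point of a chain, including the reflex vertices.

**Proposition 6.** *There are $\ell>0$ and at most $2m$ wedges*
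$$V_j=O_j+\{re_\theta:r\ge0,\ \theta_j\le\theta\le\theta_{j+1}\},$$
*with openings $\beta_j=\theta_{j+1}-\theta_j\in(0,\pi/2)$ summing to $2\pi$, and sets $T_j\subset V_j$, such that:*

* *(a) $(V_j,T_j)$ is congruent to $V_{\beta_j}$ with a horn of length $\ell\beta_j$, and the base of $T_j$ lies on $\partial Q$;*
* *(b) the interiors of the sets $V_j\setminus T_j$ are disjoint from each other and from $Q$;*
* *(c) the function $\tau(\theta)=O_j\cdot e_\theta^\perp$, $\theta_j\le\theta\le\theta_{j+1}$, is continuous, $2\pi$-periodic and of mean zero, and*
$$\sum_j|T_j|-|Q|\ge\frac12\int_0^{2\pi}(\tau'^2-\tau^2)\,d\theta\ge0.\tag{2}$$

*Proof.* **Step 1: rays.** Put the origin in the interior of $Q$. On the universal cover $\widetilde\Omega$ the argument is a continuous real function. Order the boundary line of $\widetilde\Omega$ counterclockwise. It consists of consecutive lifted chains $\Gamma_k$, $k\in\mathbb Z$.

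For $\theta\in\mathbb R$ let $I(\theta)\ni0$ be the interior of $\{x\cdot e_\theta^\perp:x\in Q\}$. For $s\in I(\theta)$ let
$$H(\theta,s)=\max\{r:re_\theta+se_\theta^\perp\in Q\}.$$
The *ray* $(\theta,s)$ is $\{re_\theta+se_\theta^\perp:r\ge H(\theta,s)\}$, lifted so that its argument tends to $\theta$. Its initial point is its *foot*.

Two rays with different feet meet at most once, and then they cross. Since $\widetilde\Omega$ is a topological strip, we obtain:

**(O)** *Two rays with different feet are disjoint if and only if the order of their feet agrees with the lexicographic order of their pairs $(\theta,s)$.*

**Step 2: thresholds.** Suppose a foot is interior to a chain. By strict convexity the ray is transversal to the chain there, and outside a neighbourhood of the foot it has positive distance from $Q$. Hence the feet of nearby rays vary continuously, and $H(\theta,\cdot)$ is locally strictly convex.

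By (O), for fixed $\theta$ the foot increases with $s$. So the values of $s$ whose foot is interior to $\Gamma_k$ form an interval $(b_{2k}(\theta),b_{2k+2}(\theta))$, possibly empty, where
$$b_{2k}(\theta)=\inf I(\theta)+|\{s:\text{the foot of }(\theta,s)\text{ precedes }\Gamma_k\}|.$$
On this interval $H(\theta,\cdot)$ is strictly convex. Let $b_{2k+1}(\theta)\in[b_{2k},b_{2k+2}]$ be the point before which it decreases and after which it increases.

We have $b_j\le b_{j+1}$ and $b_{j+2m}(\theta+2\pi)=b_j(\theta)$. The argument varies by less than $\pi$ along a ray. Hence, for fixed $j$,
$$b_j(\theta)=\sup I(\theta)>0\ \text{ for }\theta\ll0,\qquad b_j(\theta)=\inf I(\theta)<0\ \text{ for }\theta\gg0.\tag{3}$$

Each $b_j$ is continuous. Indeed, all but finitely many $s\in I(\theta)$ lie in some interval $(b_i(\theta),b_{i+1}(\theta))$. By transversality the index $i$ of such an $s$ is unchanged when $\theta$ varies slightly, and dominated convergence applies.

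**Step 3: cells.** Call $\Gamma_k$ *visible from $\theta$* if $b_{2k}(\theta)<b_{2k+2}(\theta)$. The closure of the corresponding set of feet is then an arc, which is a graph over $[b_{2k},b_{2k+2}]$. Its points over $b_{2k},b_{2k+1},b_{2k+2}$ depend continuously on $\theta$, because the $b_i$ do and $\Gamma_k$ contains no segment.

Let $j\in\{2k,2k+1\}$ and $\theta\le\theta'$. Call $(j,\theta,\theta')$ *good* if $\Gamma_k$ is visible from both $\theta$ and $\theta'$, and the point $x$ over $b_j(\theta)$ strictly precedes the point $x'$ over $b_{j+1}(\theta')$.

For a good triple, take rays of directions $\theta$ and $\theta'$ with feet interior to $\Gamma_k$ and close to $x$ and $x'$. They are disjoint by (O). The part of $\widetilde\Omega$ between them is complete, flat and locally convex. Its shortest paths are therefore segments, so it projects isometrically onto a convex set.

Letting the feet tend to $x$ and $x'$, we obtain a convex set $S$ whose interior misses $Q$. It is bounded by the arc $xx'$ and two half-lines of directions $\theta,\theta'$. By convexity, each interior point of the arc is the foot of a ray in every direction of $[\theta,\theta']$.

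If $j$ is odd, the arc thus lies in the increasing part of the graph of $H(\theta,\cdot)$. Its outer normals have angles below $\theta$ and within $\pi/2$ of $\theta'$, so $\beta=\theta'-\theta<\pi/2$. If $\beta>0$, then, up to boundaries, $S=V\setminus T$ with $T$ a horn in a wedge $V$ of opening $\beta$. For even $j$ the mirror image of this statement holds, using $H(\theta',\cdot)$.

Define $L_j(\theta,\theta')=l(T)$ for good triples with $\beta>0$. For good triples with $\beta=0$ let $L_j=b_{j+1}(\theta)-b_j(\theta)$, and for all other triples let $L_j=0$.

This function is continuous on $\{\theta\le\theta'\}$. The good set is relatively open, and (1) gives continuity on it. If $L_j\ge\delta>0$ along a convergent sequence, then $|x-x'|\ge\delta$, so a subsequence of the arcs converges to a nondegenerate subarc of $\Gamma_k$. This subarc has positive width in every direction. By continuity of the $b_i$, the limiting triple is good.

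**Step 4: a fixed point.** Take as variables $\theta_0\in[-K,K]$ and $\beta_0,\dots,\beta_{2m-1}\ge0$ with sum $2\pi$, extended periodically. Put $\theta_{j+1}=\theta_j+\beta_j$, $\tau_j=b_j(\theta_j)$, $L_j=L_j(\theta_j,\theta_{j+1})$, and
$$\Phi=\sum_{j=0}^{2m-1}(\tau_j+\tau_{j+1})\tan\big(\tfrac12\min(\beta_j,\pi/2)\big).$$
For large $K$, (3) gives $\Phi>0$ at $\theta_0=-K$ and $\Phi<0$ at $\theta_0=K$. For $\eta>0$ apply Brouwer's theorem to
$$\theta_0\mapsto\text{the point of }[-K,K]\text{ nearest to }\theta_0+\Phi,\qquad \beta_j\mapsto\frac{2\pi(L_j+\eta)}{\sum_i(L_i+\eta)}.$$
Letting $\eta\to0$ along a subsequence gives a configuration with $\Phi=0$ and $L_j=\ell\beta_j$ for all $j$, where $\ell\ge0$.

We claim $\ell>0$. Since $\Phi=0$, the $\tau_j$ are neither all positive nor all negative. So some $j\in\{2k,2k+1\}$ satisfies $\tau_j\le0\le\tau_{j+1}$, with $\beta_j>0$ or $\tau_j<\tau_{j+1}$.

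If $\beta_j=0$, then $L_j=\tau_{j+1}-\tau_j>0$. If $\beta_j>0$, the rays $(\theta_j,s)$ and $(\theta_{j+1},-s)$ are disjoint for small generic $s>0$, because their arguments stay close to $\theta_j$ and $\theta_{j+1}$. The first foot lies on a chain of index at least $k$, and the second on a chain of index at most $k$. By (O) both lie on $\Gamma_k$, in this order, after $x$ and before $x'$. So the triple is good and $L_j>0$. This proves the claim.

If $\beta_j=0$, then $L_j=0$ and hence $\tau_j=\tau_{j+1}$. Discard these indices. The remaining triples are good, which gives (a). Also $\tau(\theta_j)=\tau_j$ from both sides, and $\int\tau=\Phi=0$.

**Step 5: disjointness and area.** The interior of $V_j\setminus T_j$ is swept out by rays with feet in the open base and directions in $(\theta_j,\theta_{j+1})$. On $\widetilde\Omega$, both the bases and these intervals are ordered by $j\in\mathbb Z$. Thus (O) gives (b).

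Let $B_R$ be a large disc centred at $0$, and compute $|V_j\cap B_R|$ as $\frac12\oint x\times dx$. On the line $re_\theta+se_\theta^\perp$ we have $x\times dx=-s\,dr$, and the apex has $r=-\tau'$. Since $\tau''=-\tau$ on each interval, summation gives
$$\sum_j|V_j\cap B_R|=\pi R^2+\frac12\sum_j\big[\tau\tau'\big]_{\theta_j}^{\theta_{j+1}}=\pi R^2+\frac12\int_0^{2\pi}(\tau'^2-\tau^2).$$
By (b) the left side is at most $\pi R^2-|Q|+\sum|T_j|$. Wirtinger's inequality completes the proof of (2). ∎

The use of a mean-zero condition and Wirtinger's inequality here was suggested by work on Menzin's conjecture [LT].

Let $0\le u\le1$ be admissible for $P$. The function equal to $u$ on $V_j\setminus T_j$ and to $1$ on $T_j$ is admissible for $T_j$ in $V_j$. Hence
$$C_G(P)\ge\sum_jC_G(T_j;V_j).\tag{4}$$

## 3. From horns to right triangles

**Proposition 7.** *For every horn $T$ in $V=V_\beta$ and every $G\in\mathcal G$,*
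$$C_G(T;V)\ge E_G(\beta,l(T)).$$

*Proof.* Put $k=\cot\beta$, $c_0=k\,l(T)$ and $\Delta=V\cap\{x\le c_0\}$. By mollification, interpolation, a small perturbation and truncation, it suffices to consider admissible $u$ that are piecewise affine with finitely many pieces, with $0\le u\le1$ and with $u_x\ne0$ where $0<u<1$.

Let $U_t$ be the component of $V\cap\{u\ge t\}$ containing $T$. Let $\mu(t,y)$ be the length of its horizontal section at height $y$. Except for finitely many $t\in(0,1)$, the function $\mu(t,\cdot)$ is continuous and piecewise affine, positive on an interval $[0,Y_t)$ and zero afterwards.

**The new level sets.** Let $c=c(t)$ be the largest number such that
$$D(y)=\int_y^\infty\big(\mu(t,s)-(c-ks)_+\big)\,ds\ge0\quad\text{for all }y\ge0.$$
The section length of $T$ minus that of $\Delta$ has integral zero, and is first nonpositive and then nonnegative. Hence $c\ge c_0$. Taking $y=Y_t$ shows that $c/k\le Y_t$. By maximality, $D(y_1)=0$ for some $y_1\le c/k$.

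Let $F$ be the least concave majorant on $[0,\infty)$ of
$$\int_0^y\big(\mu+\min(ks,c)\big)\,ds=cy+D(0)-D(y),$$
and put $X(t,y)=F'(y)$. Then $X(t,\cdot)$ is continuous, piecewise affine, nonincreasing, and equal to $c$ on $[y_1,\infty)$.

Define $U_t^*=V\cap\{x\le X(t,y)\}$. This set contains $\Delta$, and its section lengths are $\mu^*=X-\min(ky,c)$. The gap between $F$ and the function it majorizes is
$$Z(t,y)=\int_0^y(\mu^*-\mu)\,ds\ge0.$$
It vanishes for $y\ge Y_t$, and $X$ is constant on each component of $\{y:Z>0\}$.

**They are nested.** Let $t_1>t_2$, and use subscripts accordingly. Then $\mu_1\le\mu_2$ and $c_1\le c_2$. Suppose $X_1(y)>a>X_2(y)$ for some $y$ and $a$. Put $z_1=\sup\{X_1>a\}$ and $z_2=\inf\{X_2\le a\}$. Then $z_2<z_1\le c_1/k$ and $Z_1(z_1)=Z_2(z_2)=0$. Integrating over $(z_2,z_1)$ gives
$$\int\mu_1\ge\int\mu_1^*>\int\mu_2^*\ge\int\mu_2,$$
a contradiction. Thus $U_{t_1}^*\subset U_{t_2}^*$.

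**The energy decreases.** The break points of $X(t,\cdot)$ and its values there are semialgebraic functions of $t$. After discarding finitely many more levels they are analytic. At the remaining levels $Z_t=\int_0^y(\mu_t^*-\mu_t)$. Since $Z\ge0$,
$$Z_t=0\quad\text{wherever }Z=0.\tag{5}$$

The function $\Psi(a,b)=bG(a/b)$ is convex, homogeneous of degree one, and nondecreasing in $a$. Take sums over the points of $\partial U_t$ in the interior of $V$ at a generic height $y<Y_t$. Then
$$-\mu_t=\sum\frac1{|u_x|},\qquad \mu_y+\iota k=\sum\frac{u_y}{|u_x|},\qquad \lambda:=\sum\frac{|\nabla u|}{|u_x|}\ge\sqrt{1+(\mu_y+\iota k)^2},$$
where $\iota=1$ if the section reaches the line $x=ky$, and $\iota=0$ otherwise. A change of variables and Jensen's inequality give
$$\int_VG(|\nabla u|)\ge\int_0^1\!\int_0^{Y_t}\Psi(\lambda,-\mu_t)\,dy\,dt.$$

Almost everywhere on $\{Z=0\}\cap[0,c/k]$ we have $X_y=\mu_y+k$ and, by (5), $X_t=\mu_t$. Thus $\mu_y+\iota k\le X_y\le0$, and so $\lambda\ge\sqrt{1+X_y^2}$.

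Now let $B\subset(0,Y_t)$ be a component of $\{Z>0\}$, and put $B'=B\cap(0,c/k)$. On $B'$ we have $X_y=0$, and $X_t$ is constant. By (5), $X_t|B'|=\int_B\mu_t$. Also $|B'|\le\int_B\lambda$. Therefore
$$|B'|\,\Psi(1,-X_t)\le\Psi\Big(\int_B\lambda,-\int_B\mu_t\Big)\le\int_B\Psi(\lambda,-\mu_t).$$
Combining the two cases,
$$\int_0^1\!\int_0^{c/k}\Psi\Big(\sqrt{1+X_y^2},-X_t\Big)\,dy\,dt\le\int_VG(|\nabla u|).\tag{6}$$

The same comparisons give $\sqrt{1+X_y^2}\le-X_t\operatorname{Lip}(u)$ for $y<c/k$. Hence $u^*=\int_0^1\mathbf 1_{U_t^*}\,dt$ is Lipschitz on $V$. It has compact support and equals $1$ on $\Delta$, and its energy is the left side of (6). ∎

## 4. A quadratic formula for the right triangle

Fix $0=\rho_0<\rho_1<\dots<\rho_{N+1}=M$ and $0<\sigma_0<\dots<\sigma_N$. In this section $G(0)=0$, $G$ has slope $\sigma_i$ on $[\rho_i,\rho_{i+1}]$, and $G=+\infty$ on $(M,\infty)$. Call such a $G$ *discrete*.

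Put $\delta_i=\rho_{i+1}-\rho_i$ and $g_i=\sigma_i-\sigma_{i-1}$. Give $\mathbb R^N$ the inner product $\langle a,b\rangle=\sum_{i=1}^Ng_ia_ib_i/\rho_i$. For $w\in\mathbb R^N$ set
$$w_0=1,\qquad w_{N+1}=0,\qquad d_i=\frac{w_i-w_{i+1}}{\delta_i}\ \ (0\le i\le N),\qquad d_{N+1}=0,$$
$$\Lambda(w)=\sum_{i=0}^N\sigma_i\delta_id_i=\sigma_0+\langle\rho,w\rangle,\qquad \mathcal D(w)=\sum_{i=0}^N\sigma_i\delta_id_i^2.$$

Let $\bar w$ minimize $\mathcal D$ on $\mathbb R^N$, with value $\mathcal D_0$, and always write $z=w-\bar w$. Then $\mathcal D(w)=\mathcal D_0+\langle z,\mathsf Az\rangle$, where $\mathsf A$ is self-adjoint and positive definite, and
$$g_i(\mathsf Az)_i/\rho_i=\sigma_id_i-\sigma_{i-1}d_{i-1}.\tag{7}$$
Put $\mathsf K_\beta=\sqrt{\mathsf A}\tanh(\beta\sqrt{\mathsf A})$.

**Proposition 8.** *For discrete $G$,*
$$E_G(\beta,l)=\min_{w\in[0,\infty)^N}\Big\{\tfrac12\beta\mathcal D_0+\tfrac12\langle z,\mathsf K_\beta z\rangle+l\Lambda(w)\Big\}.\tag{8}$$
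*The minimizing $w$ satisfies*
$$\langle\mathsf K_\beta z,\mathsf Az\rangle\le l\Lambda(w).\tag{9}$$
*Moreover, $E_G(\beta,l)$ is attained by a function $u$ with $|\nabla u|\ge\rho_1$ almost everywhere on $\{u>0\}\setminus\Delta(\beta,l)$.*

*Proof.* **Step 1: the optimality conditions.** Let $w$ be the minimizer in (8). Extend it to $0\le\theta\le\beta$ by
$$w(\theta)=\bar w+\cosh\big((\beta-\theta)\sqrt{\mathsf A}\big)\cosh\big(\beta\sqrt{\mathsf A}\big)^{-1}z.$$
Then $w''=\mathsf A(w-\bar w)$, $w'(\beta)=0$ and $w'(0)=-\mathsf K_\beta z$. Integration by parts shows that the minimum in (8) equals
$$l\Lambda(w(0))+\frac12\int_0^\beta\big(\mathcal D(w)+\langle w',w'\rangle\big)\,d\theta.\tag{10}$$

Let $x_*=(l\cot\beta,l)$ be the upper vertex of $\Delta=\Delta(\beta,l)$, and let $h(\theta)=x_*\cdot e_\theta$. Define
$$r_i=h+d_i,\qquad v_i=\rho_ih+1-w_i\qquad(0\le i\le N+1),$$
$$s_i=v_i'/\rho_i=h'-w_i'/\rho_i\qquad(1\le i\le N+1).$$
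Since $h'(0)=l$ and $h'(\beta)=0$, we have $s_i(\beta)=0$, and the optimality conditions in (8) read
$$s_i(0)\ge0,\qquad s_i(0)\,w_i(0)=0.\tag{11}$$

By (7), at $\theta=0$,
$$\langle\mathsf K_\beta z,\mathsf Az\rangle=\sum_{i=1}^N\rho_i(l-s_i)(\sigma_{i-1}d_{i-1}-\sigma_id_i).$$
If $s_i>0$, then $w_i=0$, so $d_{i-1}\ge0\ge d_i$. Hence the sum is at most
$$l\sum_{i=1}^N\rho_i(\sigma_{i-1}d_{i-1}-\sigma_id_i)=l\big(\Lambda(w)-M\sigma_Nd_N\big)\le l\Lambda(w).$$
This proves (9).

**Step 2: a maximum principle.** From $v_{i+1}-v_i=\delta_ir_i$ and (7) we get
$$\delta_ir_i'=\rho_{i+1}s_{i+1}-\rho_is_i\ \ (0\le i\le N),\qquad g_is_i'=\sigma_{i-1}r_{i-1}-\sigma_ir_i\ \ (1\le i\le N),\tag{12}$$
where $\rho_0s_0=0$. For $1\le i\le N+1$ put $a_i=r_{i-1}-r_i$ and $y_i=\sigma_{i-1}(r_{i-1}+s_i')$. Then
$$y_i=\sigma_i(r_i+s_i')=\frac{\sigma_{i-1}\sigma_i}{g_i}a_i\ \ (i\le N),\qquad y_{N+1}=\sigma_Na_{N+1},\qquad\sum_{i=1}^{N+1}\rho_ia_i=1.$$
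In particular $\sigma_i(s_{i+1}-s_i)'=y_{i+1}-y_i$. Therefore (12) gives
$$a_i'=\frac{\rho_{i-1}}{\delta_{i-1}}(s_i-s_{i-1})+\frac{\rho_{i+1}}{\delta_i}(s_i-s_{i+1}),\tag{13}$$
$$a_i''=\frac{\rho_{i-1}}{\sigma_{i-1}\delta_{i-1}}(y_i-y_{i-1})+\frac{\rho_{i+1}}{\sigma_i\delta_i}(y_i-y_{i+1}).\tag{14}$$
The first terms are absent for $i=1$, and the second terms for $i=N+1$.

We claim that **$a_i>0$ on $(0,\beta]$ for all $i$.** Let $\phi=\min_iy_i$. By (14), at each point $\phi$ is touched from above by a smooth function with nonpositive second derivative there. So $\phi$ is concave. Also $\phi'(\beta-)=0$, so $\phi$ is nondecreasing.

If $\phi$ is constant, a minimal $y_i$ at an interior point has $y_i''\ge0$ there. By (14) its neighbours are minimal too. So all the $y_i$ are equal, and they are positive because $\sum\rho_ia_i=1$.

Otherwise $\phi'(0+)>0$, and it suffices to show $\phi(0)\ge0$. Suppose $y_i(0)=\phi(0)<0$. Then $d_{i-1}(0)<d_i(0)$, which forces $i\le N$ and $w_i(0)>0$. By (11) and (13), $a_i'(0)\le0$. This contradicts $\phi'(0+)>0$ and proves the claim.

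It follows that $d_0\ge\dots\ge d_N\ge0$ and $w_i\ge0$ on $[0,\beta]$. Let $q$ be the first index with $w_q(0)=0$. Then
$$s_i(0)=0\ \ (i<q),\qquad r_i(0)=h(0)\ \text{ and }\ 0\le s_i(0)\le l\ \ (i\ge q).\tag{15}$$

**Step 3: the function $u$.** On $V_\beta$ define the $M$-Lipschitz function
$$u(x)=\min\Big\{1,\ \min_{0\le\theta\le\beta}\ \max_{0\le i\le N+1}\big(v_i(\theta)-\rho_i\,x\cdot e_\theta\big)\Big\}.$$
Since $v_0=0$, it is nonnegative, and it has compact support. For $0<t\le1$,
$$\{u\ge t\}=\{x\in V_\beta:x\cdot e_\theta\le h_t(\theta)\text{ for all }\theta\},\qquad h_t=\max_{i\ge1}\frac{v_i-t}{\rho_i}.$$

Put $t_i=v_i-\rho_ir_i$. Then $t_0=0$, $t_{N+1}=1$ and $t_i-t_{i-1}=\rho_ia_i\ge0$. The maximum defining $h_t$ is attained at the index $i$ with $t_{i-1}\le t\le t_i$. In particular $h_1=h$, so $\{u=1\}=\Delta$.

Where $t_{i-1}<t<t_i$, we have $r_i<h_t<r_{i-1}$, $h_t'=s_i$ and $h_t+h_t''=h_t+s_i'>0$. Where the index changes, $h_t'$ can only jump upwards. So $h_t$ is the support function of a convex arc, consisting of the points $h_te_\theta+h_t'e_\theta^\perp$ and of segments at the jumps.

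This arc ends on the upper edge of $V_\beta$, since $s_i(\beta)=0$. By (15), for $t<1$ it starts on the lower edge, unless its initial index is $q$. In that case we complete it by a vertical segment of length $s_q(0)$. The completed arc is the level line $\{u=t\}$. These lines are disjoint and fill $\{0<u<1\}$.

Consequently $V_\beta\setminus\Delta$ is tiled by the following sets of points $x=re_\theta+se_\theta^\perp$. On each we also define functions $\rho$ and $\sigma$.

| piece | description | $u$ | $\rho$ | $\sigma$ |
|---|---|---|---|---|
| $\mathcal N_0$ | $s=s_1,\ r\ge r_0$ | $0$ | $0$ | $y_1/(r+s_1')$ |
| $\mathcal N_i$, $1\le i\le N+1$ | $s=s_i,\ r_i\le r\le r_{i-1}$ | $v_i-\rho_ir$ | $\rho_i$ | $y_i/(r+s_i')$ |
| $\mathcal T_i$, $1\le i\le N$ | $r=r_i$, $s$ between $s_i$ and $s_{i+1}$ | $t_i$ | $t_i'/(s-r_i')$ | $\sigma_i$ |
| rectangle | $\theta=0,\ r_q\le r\le r_{q-1},\ 0\le s\le s_q$ | $v_q-\rho_qr$ | $\rho_q$ | $\sigma_{q-1}$ |

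If $q=1$, add the half-strip $\theta=0$, $r\ge r_0$, $0\le s\le s_1$, with $u=\rho=0$ and $\sigma=\sigma_0$. Pieces of zero area are ignored.

**Step 4: $u$ is a minimizer.** We have $dx=(dr-s\,d\theta)e_\theta+(ds+r\,d\theta)e_\theta^\perp$ and
$$t_i'=\rho_i(s_i-r_i')=\rho_{i+1}(s_{i+1}-r_i').$$
It follows that $\nabla u=-\rho e_\theta$ on every piece, and that $\rho_i\le\rho\le\rho_{i+1}$ on $\mathcal T_i$. The formulas for $y_i$ give $\sigma_{i-1}\le\sigma\le\sigma_i$ on $\mathcal N_i$, with $\sigma_{-1}=0$ and $\sigma_{N+1}=\infty$. Thus $\sigma$ is always a subgradient of $G$ at $\rho$.

The form $\omega=\sigma\,e_\theta^\perp\cdot dx$ is closed on each piece. Indeed, it equals $y_i\,d\theta$ on $\mathcal N_i$ (with $y_0=y_1$), $\sigma_i(ds+r_i\,d\theta)$ on $\mathcal T_i$, and $\sigma_{q-1}\,ds$ on the rectangle and half-strip. Its restrictions to common boundaries agree, and it vanishes along the edges of $V_\beta$.

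Let $0\le U\le1$ be admissible. Then $U-u$ vanishes on $\Delta$. Stokes' theorem for $(U-u)\omega$, applied in the coordinates of each piece, gives
$$\int_{V_\beta\setminus\Delta}\sigma e_\theta\cdot\nabla(U-u)=0.$$
On the other hand,
$$G(|\nabla U|)\ge G(\rho)+\sigma(|\nabla U|-\rho)\ge G(|\nabla u|)-\sigma e_\theta\cdot\nabla(U-u).$$
Integration shows that $u$ attains $E_G(\beta,l)$.

**Step 5: the energy of $u$.** Let $w(\rho,\theta)$ be the piecewise linear interpolant in $\rho$ of the values $w_i(\theta)$ at the nodes $\rho_i$. Fix $\rho\in(\rho_i,\rho_{i+1})$, and put $d=d_i=-w_\rho$ and $b=w_\theta/\rho$.

By the table, the set $\{|\nabla u|>\rho\}$ is bounded by the curve $x(\theta)=x_*+de_\theta-be_\theta^\perp$ and by segments. We compute its area as $\frac12\oint(x-x_*)\times dx$. The curve contributes
$$\frac12\int_0^\beta\big(d(d-b')+b(d'+b)\big)=\frac12\int_0^\beta(d^2+b^2+2bd')+\frac12d(0)b(0).$$

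The upper edge of $V_\beta$ and the vertical side of $\Delta$ contribute nothing. If $i\ge q$, there are no other segments, and $d(0)=0$. If $i<q$, the remaining path is $(0,-l)\to(d(0),-l)\to(d(0),-b(0))$ in coordinates centred at $x_*$. It contributes $l\,d(0)-\frac12d(0)b(0)$.

Since $b^2+2bd'=-\partial_\rho(w_\theta^2/\rho)$, in both cases
$$|\{|\nabla u|>\rho\}|=l\,d_i(0)+\frac12\int_0^\beta\Big(d_i^2-\partial_\rho\frac{w_\theta^2}{\rho}\Big)d\theta.$$
Multiply by $G'(\rho)=\sigma_i$ and integrate over $0<\rho<M$. The quotient $w_\theta^2/\rho$ vanishes at both ends, so the result is exactly (10). This proves (8). ∎

## 5. Averaging, and the proof of Theorem 1

Consider at most $2n$ angles $\beta_j\in(0,\pi/2)$ with sum $2\pi$. Put $\gamma=\pi/n$ and $\mathbb E\,\varphi(\beta)=\frac1{2\pi}\sum_j\beta_j\varphi(\beta_j)$. Pad the list with zeros to length $2n$. Jensen's inequality gives
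$$\mathbb E\,\varphi(\beta)\ge\varphi(\gamma)\quad\text{whenever }\beta\varphi(\beta)\text{ is convex on }[0,\pi/2].\tag{16}$$
Define
$$\nu=\mathbb E\beta^2-\gamma^2=\frac1{2\pi}\sum_{j=1}^{2n}(\beta_j-\gamma)^2(\beta_j+2\gamma)\in[0,3).\tag{17}$$

**Proposition 9.** *Let $\ell>0$ and $\ell_*=\ell(1-\nu/6)$. For every $G\in\mathcal G$,*
$$\sum_jE_G(\beta_j,\ell\beta_j)\ge2n\,E_G(\gamma,\ell_*\gamma).$$

*Proof.* Sums in this proof run over the nonzero angles. The partial fraction expansion of $\coth$ gives
$$1+\frac{x^2}3-x\coth x=\sum_{k\ge1}\frac{2x^4}{k^2\pi^2(k^2\pi^2+x^2)}.$$
This function times $x$ is convex on $[0,\infty)$, because
$$\Big(\frac{x^5}{1+x^2}\Big)''=\frac{20x^3+18x^5+6x^7}{(1+x^2)^3}\ge0.$$
So (16) gives, for every $\kappa>0$,
$$\mathbb E[\kappa\beta\coth\kappa\beta]\le\kappa\gamma\coth\kappa\gamma+\frac{\kappa^2\nu}3\le\Big(1+\frac{\kappa^2\nu}3\Big)\kappa\gamma\coth\kappa\gamma.$$
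By Cauchy–Schwarz it follows that, for real numbers $\zeta_j$,
$$2n\,\kappa\tanh(\kappa\gamma)\Big(\sum_j\frac{\beta_j}{2\pi}\zeta_j\Big)^2\le\Big(1+\frac{\kappa^2\nu}3\Big)\sum_j\kappa\tanh(\kappa\beta_j)\,\zeta_j^2.\tag{18}$$

First let $G$ be discrete. Let $w^j=\bar w+z^j$ be the minimizer in (8) for $(\beta_j,\ell\beta_j)$. Put $w=\sum_j\frac{\beta_j}{2\pi}w^j\ge0$ and $z=w-\bar w$. Apply (18) to each coordinate in an orthonormal eigenbasis of $\mathsf A$, with $\kappa^2$ the eigenvalue. Then (9) gives
$$
\begin{aligned}
2n\langle z,\mathsf K_\gamma z\rangle&\le\sum_j\Big(\langle z^j,\mathsf K_{\beta_j}z^j\rangle+\frac\nu3\langle\mathsf K_{\beta_j}z^j,\mathsf Az^j\rangle\Big)\\
&\le\sum_j\Big(\langle z^j,\mathsf K_{\beta_j}z^j\rangle+\frac\nu3\,\ell\beta_j\Lambda(w^j)\Big).
\end{aligned}
$$
Since $\Lambda$ is affine, $2n\gamma\Lambda(w)=\sum_j\beta_j\Lambda(w^j)$. Using $w$ as a competitor in (8),
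$$2nE_G(\gamma,\ell_*\gamma)\le\sum_j\Big(\tfrac12\beta_j\mathcal D_0+\tfrac12\langle z^j,\mathsf K_{\beta_j}z^j\rangle+\big(\ell_*+\tfrac{\nu\ell}6\big)\beta_j\Lambda(w^j)\Big)=\sum_jE_G(\beta_j,\ell\beta_j).$$

Now let $G\in\mathcal G$. Take admissible functions $u_j$ for the triangles $\Delta(\beta_j,\ell\beta_j)$, and let $M$ exceed their Lipschitz constants. Given $\eta>0$, choose a discrete $\widetilde G$ with $G\le\widetilde G\le G+\eta$ on $[0,M]$, by interpolating $G$ plus a small multiple of $s^2$. Then
$$2nE_G(\gamma,\ell_*\gamma)\le2nE_{\widetilde G}(\gamma,\ell_*\gamma)\le\sum_j\Big(\int_{V_{\beta_j}}G(|\nabla u_j|)+\eta\,|\operatorname{supp}u_j|\Big).$$
Let $\eta\to0$ and take the infimum over the $u_j$. ∎

**Proof of Theorem 1.** Take the cells of Proposition 6. The regular $n$-gon made of $2n$ copies of $\Delta(\gamma,\ell_*\gamma)$ has area
$$A_*=\pi\ell_*^2\,\gamma\cot\gamma\ge\pi\ell^2(1-\nu/3)\,\gamma\cot\gamma.$$
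An admissible function on one copy of $V_\gamma$ extends to the plane by reflections. Hence (4) and Propositions 7 and 9 give
$$C_G(P)\ge\sum_jE_G(\beta_j,\ell\beta_j)\ge2nE_G(\gamma,\ell_*\gamma)\ge C_G(R_n(A_*)).\tag{19}$$

The function $1-\beta^2/3-\beta\cot\beta$ has nonnegative Taylor coefficients. So (16) gives
$$\sum_j|T_j|=\pi\ell^2\,\mathbb E[\beta\cot\beta]\le\pi\ell^2\big(\gamma\cot\gamma-\nu/3\big).$$
Together with (2), this yields
$$A_*-|Q|\ge\frac\pi3(1-\gamma\cot\gamma)\,\ell^2\nu+\frac12\int_0^{2\pi}(\tau'^2-\tau^2)\ge0.\tag{20}$$

The function $A\mapsto C_G(R_n(A))$ is nondecreasing. It is continuous because dilation of test functions and convexity of $G$ give $C_G(\lambda K)\le\lambda C_G(K)$ for $\lambda\ge1$. Letting $\varepsilon\to0$ in (19) and (20) proves the theorem. ∎

## 6. Proof of Theorem 2

Normalize $|P|=1$, and put $\eta=\sqrt{A_*-|Q|}+\sqrt\varepsilon$. This number does not depend on $G$. We show that $\alpha(P)\le C_n\eta$ for all sufficiently small $\varepsilon$. The estimate of Theorem 2 then follows from (19) as $\varepsilon\to0$.

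Since $\alpha\le1$, we may assume that $\eta$ is small in terms of $n$. Implied constants below depend only on $n$. We take $\varepsilon$ so small that the errors of size $C_P\varepsilon$ caused by bending the sides are at most $\sqrt\varepsilon$.

The formula for $A_*$ shows that $\ell$ is bounded above and below. By (17) and (20), all $2n$ padded angles satisfy $\beta_j=\gamma+O(\eta)$. So there are $2n$ cells. Hence $P$ has $n$ convex vertices, and is therefore a convex $n$-gon. Moreover, $\ell=\ell_0+O(\eta)$, where $\pi\ell_0^2\gamma\cot\gamma=1$.

Let $O\cdot e_\theta^\perp$ be the first harmonic of $\tau$. Since $\tau$ has mean zero and $k^2-1\ge\frac35(k^2+1)$ for $k\ge2$, Parseval's identity gives
$$\int_0^{2\pi}(\tau'^2-\tau^2)\ge\frac35\sum_j\beta_j|O_j-O|^2.$$
Thus every apex $O_j$ is within $O(\eta)$ of the point $O$.

The $k$-th chain is a single circular arc, and it carries both cells $2k$ and $2k+1$. Put $j=2k+1$. The common endpoint $x_k$ of the two bases is an interior minimum of $H(\theta_j,\cdot)$. So the arc has normal $e_{\theta_j}$ at $x_k$, and $\theta_j=\theta_1+2k\gamma+O(\eta)$.

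The function $f$ describing the horn $T_j$ therefore has oscillation at most $C_P\varepsilon$. By equality of areas it takes the value $\ell\beta_j\cot\beta_j$. Hence $x_k$ is within $O(\eta)$ of $O+\ell_0\gamma\cot\gamma\,e_{\theta_j}$.

Thus the side lines of $P$ agree up to $O(\eta)$, in direction and in distance from $O$, with those of a regular $n$-gon of area $1$ centred at $O$. Consecutive lines are uniformly transversal, so the vertices also agree up to $O(\eta)$. This proves $\alpha(P)\le C_n\eta$.

For sharpness, take $G(s)=s^p$ with $1<p<2$, and let $P_t=\operatorname{diag}(e^t,e^{-t})R_n(1)$. Comparison of moments of inertia gives $\alpha(P_t)\ge c|t|$ for small $t$. By averaging, test functions for $R_n(1)$ may be taken invariant under rotation by $2\pi/n$. When such a function is transplanted to $P_t$, the first-order change of its energy is a multiple of $\int|\nabla u|^{p-2}(u_x^2-u_y^2)=0$. So $C_G(P_t)\le(1+O(t^2))C_G(R_n(1))$. Since $C_G(R_n(A))$ is a positive multiple of $A^{1-p/2}$, no exponent below $2$ is possible. ∎

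## 7. Proofs of the corollaries

**Proof of Corollary 3.** Let $K_1,K_2$ be polygons with $C_G(K_1)\ge C_G(K_2)$ for all $G\in\mathcal G$. Let $c_i$ be their logarithmic capacities and $g_i$ their Green functions with pole at infinity, extended by zero. We show that $c_1\ge c_2$. Both inequalities then follow from Theorems 1 and 2, since $\operatorname{cap}(R_n(A))^2=\chi_nA$.

For large $R$ put $L=\log(R/c_1)$, and define
$$G_R(s)=s/R\ \ (s\le1/R),\qquad G_R(s)=\tfrac12(s^2+R^{-2})\ \ (s\ge1/R).$$
With $G(s)=G_R(Ls)$, the number $C_G(K)$ is the infimum of $\int G_R(|\nabla u|)$ over test functions with $u\ge L$ on $K$.

For $K_1$ use $\min\{L,(L+\eta-g_1)_+\}$ and let $\eta\to0$. The area theorem gives $|\{g_1\le L\}|\le\pi R^2$. Hence
$$C_G(K_1)\le\pi L+\pi/2.$$

For $K_2$ use the inequality $G_R(s)\ge s\sigma-\frac12(\sigma^2-R^{-2})_+$ with $\sigma=|\nabla g_2|$. Every test function satisfies $-\int\nabla u\cdot\nabla g_2\ge2\pi L$. Since $|\nabla g_2|=|x|^{-1}+O(|x|^{-2})$,
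$$\int(|\nabla g_2|^2-R^{-2})_+=2\pi\log(R/c_2)-\pi+o(1).$$
So $C_G(K_2)\ge\pi L+\pi/2+\pi\log(c_2/c_1)+o(1)$. Letting $R\to\infty$ gives $c_1\ge c_2$.

Now suppose that $P$ has at most $n$ convex vertices and $\operatorname{cap}(P)^2=\chi_n|P|$. By the stability estimate it suffices to show that $P$ has no reflex vertex.

The polygon $P$ minimizes $\operatorname{cap}^2/\text{area}$ under small motions of each side line. Hadamard's formula $\delta\log\operatorname{cap}=\frac1{2\pi}\int_{\partial P}|\nabla g|^2\,\delta n$ applies, since the corner singularities of $\nabla g$ have order less than $1/2$. It shows that $|\nabla g|^2-\pi/|P|$ is orthogonal to the affine functions on each side. So this function changes sign at least twice on each side, and $|\nabla g|$ has a critical point along each side.

Now $|\nabla g|$ tends to $\infty$ at convex vertices and to $0$ at reflex vertices. On a side joining vertices of different types there are therefore at least three sign changes, and so at least two critical points. If $P$ has $N$ vertices and one of them is reflex, we get more than $N$ critical points in total.

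But the Schwarz–Christoffel formula gives $|\nabla g|=C\prod_{j=1}^N|e^{it}-e^{it_j}|^{-\mu_j}$ on $\partial P$, with $\mu_j\neq0$. The logarithmic derivative $-\frac12\sum_j\mu_j\cot\frac{t-t_j}2$ is a rational function of $e^{it}$ of degree $N$, so it has at most $N$ zeros. This is a contradiction. ∎

**Proof of Corollary 4.** Part 1 follows from Theorems 1 and 2, because $C_{s^p}(R_n(A))$ is a positive multiple of $A^{1-p/2}$.

For part 2, write $\mathcal B$ for the Bernoulli energy and define $a>0$ by $(p-1)a^p=\lambda$. Let $G(s)=s^p+\lambda$ for $s\ge a$, and let $G$ be linear on $[0,a]$ with $G(0)=0$. Then $G\in\mathcal G$ and $G(s)\le s^p+\lambda\mathbf 1_{s>0}$. Hence, with $R=R_n(|P|)$,
$$\mathcal B(P)\ge\lambda|P|+C_G(P)\ge\lambda|R|+C_G(R).$$

Let $2l$ be the side of $R$. Restriction to the $2n$ wedges gives $C_G(R)\ge2nE_G(\gamma,l)$. As in §5, $E_G(\gamma,l)$ is the infimum of $E_{\widetilde G}(\gamma,l)$ over discrete interpolants $\widetilde G\ge G$ with $\rho_1=a$.

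The minimizers in Proposition 8 satisfy $|\nabla u|\ge a$ almost everywhere on $\{u>0\}\setminus\Delta$. There $\widetilde G(|\nabla u|)\ge|\nabla u|^p+\lambda$. Reflecting these minimizers gives $\mathcal B(R)\le\lambda|R|+C_G(R)\le\mathcal B(P)$. ∎

**Proof of Corollary 5.** Let $M=\operatorname{Lip}(u)$. For $0\le v\le1$ admissible for $R_n(|P|)$ and $s\in[0,M]$, put
$$F(v,s)=\int(|\nabla v|-s)_+-\int(|\nabla u|-s)_+.$$
This is convex in $v$ and continuous in $s$. For every probability measure $\mu$ on $[0,M]$, Theorem 1 with $G=\int(\cdot-s)_+\,d\mu(s)$ gives $\inf_v\int F\,d\mu\le0$. These measures form a compact convex set, so the minimax theorem provides a sequence $v_k$ with $\limsup_k\max_sF(v_k,s)\le0$.

The gradients of the $v_k$ are bounded in $L^1$, so the $v_k$ are bounded in $L^2$. A subsequence converges in $L^1_{\rm loc}$ to some $u^*\in L^2$, which equals $1$ on $R_n(|P|)$. Lower semicontinuity in $BV$ gives $F(u^*,s)\le0$ for every $s$, with any singular part of the derivative counted by its total variation.

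The case $s=M$ shows that $u^*$ is $M$-Lipschitz, and hence tends to $0$ at infinity. Finally, on $[0,M]$ every $G\in\mathcal G$ is a positive mixture of the functions $(\cdot-s)_+$. ∎
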